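# Random-loop method for pairing phenomena: Proof of the Kosterlitz–Thouless super-counter-fluid of two-species hardcore bosons

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that the half-filled two-component hardcore Bose–Hubbard model on the square lattice has a Kosterlitz–Thouless (KT) super-counter-fluid phase. For equal hoppings and sufficiently strong repulsion, the one-body correlations decay exponentially at every temperature. At all sufficiently low temperatures, the pair-correlation function has a power-law lower bound whose exponent tends to zero with the temperature. The proof maps the world-lines to random loops and uses the recently established Néel order of the spin-1/2 Heisenberg ground state.

---

A mixture of ultracold bosons in an optical lattice can carry a supercurrent even when it is a Mott insulator. In the super-counter-fluid (SCF) predicted by Kuklov and Svistunov [1], particles of one species bind to holes of the other. Then $a^\dagger b$ is ordered while $a$ and $b$ are not. Counterflow correlations have since been observed with cold atoms [2]. For hardcore bosons on the square lattice, the evidence is numerical. Worm simulations located the SCF ground state [3] and followed its stiffness to finite temperature [4]. Ohgoe and Kawashima [5] introduced a pair-worm and measured the pair-correlation function itself. They found a power law at low temperature, together with exponential one-body decay.

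We know of no proof of this behavior, and there are three obstacles to one. The Fröhlich–Spencer theorem [6] and its recent extensions [7] concern classical models. The Hamiltonian contains no pair hopping, so the usual infrared bound [8] does not apply to $a^\dagger b$. Finally, to second order in the hopping the model is the Heisenberg antiferromagnet, which is expected to be disordered at every positive temperature. Even the ground-state order of that antiferromagnet was proved only recently, by Chadha *et al.* [9]. Mishra and Senthilkumar [10] then carried it over to the ground state of the fermionic Hubbard model.

In this Letter, we prove the existence of the KT phase. Higher-order exchange processes produce rare places, called hubs, where many loops are reconnected uniformly at random. An infrared bound for $a^\dagger b$ shows that the hubs form a well-connected graph. The counterflow on this graph is an integer flow with slowly varying weights, and a multiscale argument gives the power law.

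The model is defined on the $L\times L$ torus, with $L$ even, by

$$H=-t\sum_{\langle xy\rangle}T_{xy}+\frac U2\sum_xQ_x ,$$

where $T_{xy}=a_x^\dagger a_y+b_x^\dagger b_y+{\rm h.c.}$ and $Q_x=(n_{{\rm a}x}+n_{{\rm b}x}-1)^2$. Both species are hardcore. This is the model of Ref. [5] with $t_{\rm a}=t_{\rm b}=t$ and the chemical potential of half filling. In the grand canonical state at inverse temperature $\beta$, let

$$C_{\rm a}(x)=\langle a_0^\dagger a_x\rangle=\langle b_0^\dagger b_x\rangle,\qquad C_{\rm pair}(x)=\langle a_0b_0^\dagger a_x^\dagger b_x\rangle .$$

**Theorem.** *Fix a sufficiently large $U/t$.*

*(i) For all $\beta$ and $L$, $\;0\le C_{\rm a}(x)\le2(32t/U)^{|x|_1}$.*

*(ii) For every $\eta>0$ there is $\beta_0$ with the following property. For each $\beta\ge\beta_0$ there is $c_\beta>0$ such that, for all sufficiently large $L=2^k$ and $1\le n\le L/4$,*

$$C_{\rm pair}((n,0))\ge c_\beta n^{-\eta}\ \ (n\text{ odd}),\qquad \frac1{n^4}\sum_{x,y\in[1,n]^2}C_{\rm pair}(x-y)\ge c_\beta n^{-\eta}.$$

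*(iii) If $\beta t^2/U\ge1$ and $x\neq0$, then $C_{\rm pair}(x)\le|x|^{-cU/(\beta t^2)}$ for an absolute constant $c>0$.*

Part (ii) is the main result. Its proof uses the following statement, which is Corollary 1.3 of Ref. [10] and rests on the computer-assisted theorem of Ref. [9].

**(N)** *Take any translation-invariant state that minimizes the energy density of the spin-1/2 Heisenberg antiferromagnet on $\mathbb Z^2$. Average it over spin rotations, symmetries of the square and time reversal. Then the measure with Fourier coefficients $\langle S_0^1S_x^1\rangle$ has an atom of mass at least $0.00076$ at $(\pi,\pi)$.*

We use units with $t^2/U=1$, so $U=t^2$ and $t$ is large. Constants $C,c$ are absolute unless they carry a subscript. Norms of space-time functions include the sum over sites or bonds and the integral over imaginary time.

We begin with the loop representation, an analogue of those for quantum magnets [11]. Call a site a *spin* site if it is singly occupied and a *charge* site otherwise. A hop, which we call a *link*, changes the type of both its sites. At each link, join the two spin segments and join the two charge segments. Space-time then decomposes into spin loops and charge loops.

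Draw an upward arrow on the states $A$ and $AB$, and a downward arrow on $B$ and $0$. The sixteen nonzero matrix elements of $T_{xy}$ correspond to the four patterns of types and the four orientations of the two strands. Hence an unoriented configuration has probability

$$Z^{-1}\,t^{\#\text{links}}\,e^{-(U/2)(\text{total charge length})}\,2^{\#\text{loops}}. \tag{1}$$

We also use the basis

$$|S,+\rangle=\frac{|A\rangle+|B\rangle}{\sqrt2},\qquad |S,-\rangle=i\,\frac{|A\rangle-|B\rangle}{\sqrt2},$$

with $|C,\pm\rangle$ built in the same way from $|0\rangle$ and $|AB\rangle$. In this basis

$$T_{xy}=\sum_{\lambda\in\{\pm\}^2}X_x^\lambda X_y^\lambda,\qquad X^\lambda=|S,\lambda_1\rangle\langle C,\lambda_2|+{\rm h.c.}$$

Each loop now carries an independent *color* $\pm$ instead of an arrow. The operator $\sigma=a^\dagger b+b^\dagger a$ equals the color on spin loops and zero on charge loops. Therefore

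$$C_{\rm pair}(x)=\tfrac12G(x,0),\qquad G(x,\tau)=P\big[(0,0)\text{ and }(x,\tau)\text{ lie on one spin loop}\big].$$

Once the links crossing two bond-bisecting planes are fixed, the two halves have identical weights. (With arrows, the reflection must also reverse every arrow.) The model is thus reflection positive, and the chessboard estimate [12] applies. Tile the torus by $n$ square columns, an even number in each direction, and modify the weight in each column $i$. The total weight divided by $Z$ is then at most $\prod_i(Z_i/Z)^{1/n}$, where $Z_i$ is the weight with modification $i$ reflected into all columns.

**Proof of (i).** We erase a path, in the spirit of Ref. [13]. For $x\ne0$, the quantity $4C_{\rm a}(x)=\langle T_{0x}\rangle$ is the weight of configurations with an extra link joining $0$ and $x$ at time zero. Suppose the charge loop through this link contains $n\ge|x|_1$ other links. Delete all $n+1$ links and turn the loop into spin segments. The result is a valid configuration, and the map is injective for a given loop. Each deletion changes the number of loops by at most one.

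Each of the first $n$ segments contributes $2\int_0^\infty e^{-U\tau/2}d\tau=4/U$ and is followed by one of four jumps. The last segment has two possible directions. Thus

$$\langle T_{0x}\rangle\le4\sum_{n\ge|x|_1}(32t/U)^n ,$$

which gives (i). ∎

The same proof gives $\langle T_{xy}\rangle\le Ct/U$ for arbitrary hopping amplitudes between $0$ and $2t$. To state a consequence, call an insertion of $|S,+\rangle\langle S,-|+{\rm h.c.}$ a *cut*. Let $E_\kappa$ denote the weight, divided by $Z$, with cuts inserted at intensity $\kappa(x,\tau)\ge0$.

**Lemma 1.** *Multiply the links and cuts by positive factors that may depend on the local states. Suppose that the mean of the factors for a process and its reverse is at most $1+w_{xy}(\tau)$ for links, where $0\le w\le1$, and at most $2$ for cuts. Then the total weight is at most $Z\exp(C\|w\|_1+2\|\kappa\|_1)$. Further insertions of norm one do not change this bound.*

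**Proof.** Apply the Trotter formula, Hölder's inequality for Schatten norms, and $\|e^F\|_p\le\|e^{(F+F^\dagger)/2}\|_p$ [14]. The logarithm of the weight is at most the time average of the logarithms of static partition functions. All weights are nonnegative, so in these we may raise the hoppings to $t(1+w)$. The cuts are bounded by their operator norm. Finally, $\partial\log Z/\partial w_{xy}=\beta t\langle T_{xy}\rangle\le C\beta$. ∎

**Proof of (iii).** This is the argument of Ref. [15]. Multiply each link whose spin arrow goes from $y$ to $y'$ by $e^{\psi(y)-\psi(y')}$. The product of these factors is

$$\exp\Big(2\sum\psi(\text{sources})-2\sum\psi(\text{sinks})\Big), \tag{2}$$

where the sources and sinks of arrows are insertions of $a^\dagger b$ and $b^\dagger a$. Lemma 1 applies with $w=\cosh\nabla\psi-1$. Take $\psi(y)=(c/\beta)\log_+(|x|/(1+|y|))$ with $c$ small. ∎

We next prove the infrared bound. Write $\sigma(u)=\sum_x\int u(x,\tau)\sigma_x(\tau)\,d\tau$ for a bounded, piecewise continuous real function $u$.

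**Lemma 2.** *Let $u_v$ be the translate of $u$ by a vector $v$ along a space or time axis. If $\ell\ge\max(1,|v|)$, then*

$$\log E_\kappa e^{\sigma(u-u_v)}\le C\ell\,\|u\|_\infty^{1/2}\|u\|_1+C\|\kappa\|_1 .$$

**Proof.** Put $\varphi=u-u_v$ and $\gamma=\ell\|u\|_\infty^{1/2}$. Since $|\sigma|\le1$, we may assume that $\gamma$ is small. The function $\varphi$ is the derivative, in the direction of $v$, of a function $f$ with $|f|\le\gamma^2$ and $\|f\|_2^2\le\gamma^2\|u\|_1$.

In the time direction, integration by parts turns $e^{\sigma(\varphi)}$ into one factor for each link or cut. This factor is inverted for the reverse process, so Lemma 1 applies with $w\le C(f_x^2+f_y^2)$.

In a space direction, write $\varphi_x=f_{x-1,x}-f_{x,x+1}$. Divide time into equal slots of length $\Delta\in[\gamma/2U,\gamma/U]$, and let bars denote slot averages. The sum over the links of one bond is a scalar product in the bosonic Fock space over $L^2([0,\beta]\times\{\pm\}^2)$. Let $\hat c$ annihilate the normalized constant function with label $\lambda$ on one slot. On either site, it acts by inserting $\sqrt{t/\Delta}\int X^\lambda d\tau$. For each slot and label, put into the scalar product the operator

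$$e^{-k\hat c^{\dagger2}/2}\,(1-k^2)^{\mathcal N/2}\,e^{k\hat c^2/2},\qquad k=\lambda_1\bar f/t ,$$

where $\mathcal N$ counts the links with that slot and label. On the constant mode this is $(1-k^2)^{-1/4}$ times a unitary squeezing operator. On the other modes it is a contraction.

On each site and slot, insert also $\exp[\frac{|\bar\varphi|}{2\Delta}\sum_\lambda(\int X^\lambda)^2]$, with time ordering understood. Call the resulting total weight $Z'$. Altogether, links are multiplied by $(1-\bar f^2/t^2)^{1/2}$, and each site and slot carries

$$\exp\Big[\sum_\lambda\frac{\lambda_1\bar\varphi+|\bar\varphi|}{2\Delta}\Big(\int X^\lambda d\tau\Big)^2\Big]. \tag{3}$$

To bound $Z'$ from above we follow Ref. [8]. Divide by the norms of the bond operators and by $\exp(\|\kappa\|_1+4^{\Delta/\beta}\|\bar\varphi\|_1)$. Maximize the modulus over all assignments to bonds and sites drawn from the finite lists $\{0,\pm\bar f_{xy}\}$ and $\{(\kappa_x,|\bar\varphi_x|)\}$. By the Schwarz inequality, both reflections of a maximizer are maximizers, with $\bar f=0$ on the reflection planes. A maximizer with the fewest nontrivial bonds therefore has none.

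Expand its site insertions. Since $\sum_\lambda(X^\lambda)^2=2$, a pair $\sum_\lambda X^\lambda(\tau)X^\lambda(\tau')$ is twice the insertion of an isometry $2^{-1/2}\sum_\lambda X^\lambda\otimes|\lambda\rangle$ and its adjoint. The four-dimensional auxiliary space is present for a time at most $\Delta$. Hölder's inequality therefore costs $2\cdot4^{\Delta/\beta}$ per pair and $1$ per cut, and the maximum is at most $Z$. The bond norms contribute at most $\exp(2\|f\|_2^2/t^2\Delta)$. Hence

$$Z'\le Z\exp\big(\|\bar\varphi\|_1+C\gamma\|u\|_1+\|\kappa\|_1\big).$$

For a lower bound, note that every term in (3) is nonnegative. In a site and slot containing a link or cut, keep only the term $1$. In any other, the first two terms give at least

$$1+(\sigma\bar\varphi+|\bar\varphi|)\Delta e^{-U\Delta/2}\ge\exp\big[(\sigma\bar\varphi+|\bar\varphi|-C\gamma|\bar\varphi|)\Delta\big].$$

Comparing the two bounds gives $E_\kappa e^{\sigma(\varphi)-\sum w}\le\exp(C\gamma\|u\|_1+\|\kappa\|_1)$. The sum runs over links and cuts. Here $w$ is $C\int_{\rm slot}|\varphi|$, summed over the sites involved, plus $\bar f^2/t^2$ for a link. Lemma 1 gives $E_\kappa e^{\sum w}\le\exp(C\gamma\|u\|_1+2\|\kappa\|_1)$. Apply the Schwarz inequality and replace $u$ by $2u$. ∎

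Set $m=10^{-3}$, and fix a sufficiently small absolute constant $\delta$ and a dyadic number $s\le c\delta^2$. A *plate* of side $\ell$ is a dyadic $\ell\times\ell$ square times a time interval of length $s$. Take disjoint space-time cubes of a common dyadic side, each with at most one plate of side $\ell$ on its floor. Let $u$ be supported on these plates and constant on each, with integral at most $\mu$ in modulus. If $\tilde u$ is its average over the cubes, then

$$\log E_\kappa e^{\sigma(u-\tilde u)}\le C_s(\mu/\ell)^{1/2}\|u\|_1+C\|\kappa\|_1 . \tag{4}$$

To see this, double the thickness until it reaches $\ell$, and then double the three sides in turn. Lemma 2 applies to each step. The coefficient $K_i$ of $\|u\|_1$ is $C\max(h,1)(\mu/\ell^2h)^{1/2}$ at thickness $h\le\ell$, and $C(\mu/h)^{1/2}$ at side $h\ge\ell$. The bound is homogeneous of degree $3/2$ in $u$. Hölder's inequality with weights proportional to $K_i^{2/3}$ therefore gives the coefficient $(\sum K_i^{2/3})^{3/2}$, which proves (4).

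Statement (N) enters only through the next lemma. Let $\mathbf N$ be the average over a square of the vector $\big(\sigma,\ i(b^\dagger a-a^\dagger b),\ (-1)^{|x|_1}(n_{\rm a}-n_{\rm b})\big)$.

**Lemma 3.** *For every $\ell$ there is $\zeta>0$ with the following property. If $t,L\ge1/\zeta$, every state with energy at most $\zeta L^2$ above the ground state has charge density at most $\delta$. Its mean of $\mathbf N^2$ over all squares of side $\ell$ is at least $6m$.*

**Proof.** Split the hopping into parts $H_0,H_\pm$ that change the interaction energy by $0,\pm U$, and put $S=(H_+-H_-)/U$. Then

$$e^SHe^{-S}=\tfrac U2\textstyle\sum Q_x+H_0+[S,H_0]+[H_+,H_-]/U+O(L^2/t).$$

On singly occupied sites the commutators reduce to $-4\sum\Pi_{xy}$, where $\Pi$ projects on $(|A,B\rangle+|B,A\rangle)/\sqrt2$. Each local term differs from this reduction by a form bounded by $C(t^{-1}+t\sum Q_x)$, with the sum over its support. Thus

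$$e^SHe^{-S}\ge-4\textstyle\sum\Pi_{xy}+\tfrac U4\sum Q_x-CL^2/t ,$$

with equality up to $O(L^2/t)$ in states without charges. Rotating the odd sites by $\pi$ about the third axis turns $\Pi$ into the singlet projector and $\mathbf N$ into the staggered Pauli vector. The conjugation changes local observables by $O(1/t)$.

A sequence of counterexamples with $\zeta\to0$, averaged over translations, therefore has a limit without charges that minimizes the Heisenberg energy density. By (N), this limit has $\langle\mathbf N^2\rangle\ge12\times0.00076>6m$, a contradiction. ∎

We now construct the hubs. From here on, $o(1)$ refers to $\beta\to\infty$ at fixed $t$, uniformly in $L$. Choose powers of two $R,r,N$ and an integer $j$ by

$$R\le\beta<2R,\qquad r\le(\log R)^{1/8}<2r,\qquad j=\lfloor\sqrt r\rfloor,\qquad 1\le\frac{jN^3}{j^{3/8}R}<8 .$$

Divide the time range $[0,R)$ into *cells* $R\times R\times R$. Divide each cell into $N^3$ *cubes* of side $D=R/N=R^{2/3+o(1)}$. The plates of side $r$ on the floor of a cube are called *boxes*.

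Let $J_1,J_2,J_3$ be the first three time intervals of length $r^{-3}$ in a box. The box is *quiet* if at most $\delta r^2$ links touch it and none does so during these intervals. It is *admissible* if it is obtained from a quiet box by adding two links on one interior bond with two spin sites, one link in $J_1$ and one in $J_3$.

In an admissible box, choose an ordered list of $j$ distinct spin sites. Sever their strands during $J_2$ and rejoin the $2j$ ends by an arbitrary pairing. We call this insertion a *hub*. Its weight is (1), with the new number of loops, multiplied by

$$\frac{p\,r^{-2j}}{(2j-1)!!},\qquad p=e^{-r^7}. \tag{5}$$

**Lemma 4.** *For large $r$, the boxes can be marked independently, each with a probability depending only on its own configuration, so that marked boxes have exactly the weights and external connections of hubs.*

**Proof.** We realize each pairing by physical links in $J_2$. The two added charges form a domino whose strands are joined below. A link inside the domino closes a loop and creates a new domino of the other type. A link between sites of opposite types exchanges their strands. Hence a domino on $(x,y)$ can move to any adjacent position $(y,z)$, carrying the strand at $z$ to $x$, with at most three links.

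Neighboring strands of opposite types are exchanged by one link. For strands of the same type, bring the domino to the opposite side of a plaquette containing them, along a route that avoids both. Move it two steps around the plaquette, and return it by two parallel links. This exchanges the two strands. Retracing the route restores all the others.

Every permutation of the strands is therefore realized by $O(r^5)$ links. Two successive links on neighboring spin sites join their lower ends and join their upper ends. Combining these operations realizes every pairing with $O(r^5)$ links and changes no other connection. The only extra loops are closed within the box.

Place the links at uniformly distributed ordered times in $J_2$, and average over the symmetries of the square. The image of the weight (5) has a density relative to (1) that depends only on the box. This density is at most $p\exp(Cr^5\log r+U)\le1$. Use it as the marking probability. ∎

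The exchange around a plaquette is absent from the Heisenberg model. This is where the higher-order processes are used.

Call a box *ordered* if it is quiet and one spin color occupies at least $(1+m)r^2/2$ sites of its floor. Some bond then has this color at both sites. Add the two links there and choose the $j$ sites in the same color, so that every pairing is allowed. Conditionally on the colored configuration outside the box, we get

$$P(\text{marked})\ge p_1P(\text{ordered}),\qquad p_1=p\,r^{-6}\Big(\frac{1+m}2\Big)^j=R^{-o(1)} . \tag{6}$$

If a cube has at least $n_0=\delta p_1(D/r)^2$ marked boxes, select one uniformly as *its hub*. All other marks are ignored.

**Lemma 5.** *For sufficiently large $t$ and then large $\beta$, any $k$ given cubes in distinct columns all lack a hub with probability at most $e^{-Dk}$.*

**Proof.** Let $\mathcal E$ be the event that every $D\times D$ square in the layer $[s,2s]$ has fewer than $n_0$ marks. By the chessboard estimate and time translation, it suffices to show $P(\mathcal E)\le e^{-L^2/D}$. Suppose this fails.

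Let $\mathcal T=\mathcal T'e^{-sH}$ be the propagator from $0$ to $\beta/2$, weighted by the conditional probability of $\mathcal E$. The Schwarz inequality gives ${\rm Tr}\,\mathcal T^\dagger\mathcal T\ge ZP(\mathcal E)^2$. Let $\nu$ be the loop measure conditioned on $\mathcal E$ and its time reflection. Its state at time zero is $\rho\propto\mathcal T^\dagger\mathcal T$, and

$${\rm Tr}\,\rho\,e^{2sH}\le\frac{Z(\beta-2s)}{Z(\beta)P(\mathcal E)^2}.$$

By Jensen's inequality, the energy of $\rho$ exceeds the ground-state energy by at most $L^2(1/sD+C/\beta)$. Lemma 3 therefore applies.

Events of probability $\exp(-L^2R^{-o(1)})$ are negligible under $\nu$. We discard three such events.

(a) By Lemma 1, we may assume there are at most $\delta^2L^2$ links during $[0,2s]$, and at most $\delta(L/r)^2$ during $J_1\cup J_2\cup J_3$. Then all but a fraction $4\delta$ of the boxes are quiet.

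(b) The boxes are conditionally independent. Hence (6) gives $E\exp(\frac{p_1}2\#\text{ordered}-\#\text{marked})\le1$. On $\mathcal E$, we may therefore assume that at most a fraction $4\delta$ of the boxes are ordered.

(c) For dyadic $\ell<r$, apply (4) with $\mu=\sqrt\ell$ and cubes of side $2\ell$. Use one plate of side $\ell$ or $2\ell$ per cube, and sum over all choices of signs. The mean absolute difference between plate and cube averages of $\sigma$ exceeds $\ell^{-1/8}$ with probability at most

$$\exp\big[(L/2\ell)^2(\log2+C_s\ell^{1/4}-\ell^{3/8})\big].$$

Fix $\ell_*$, independently of $t$, so that the last bracket is at most $-1$ for $\ell\ge\ell_*$ and the dyadic sum $\sum_{\ell\ge\ell_*}\ell^{-1/8}$ is at most $\delta$. Discard these events for $\ell_*\le\ell<r$.

On the floor of a quiet box that is not ordered, the absolute average of $\sigma$ is at most $m$ plus the charge fraction. Combine this with (a)–(c). For squares of a fixed side at least $\ell_*/\delta$ at time zero, the mean absolute average of $\sigma$ is at most $m+C\delta$.

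Each of the three spin correlations of $\rho$ is bounded in modulus by the connection probability under $\nu$, which equals the correlation of $\sigma$. Thus the mean of $\mathbf N^2$ is at most $3(m+C\delta)<6m$. This contradicts Lemma 3. ∎

The selected hubs and the strands between them form a $2j$-regular multigraph $\Gamma$. An orientation of $\Gamma$ is *Eulerian* if every out-degree is $j$. Such an orientation is compatible with $j!$ pairings at each hub. Given $\Gamma$, the arrows therefore form a uniform Eulerian orientation. The same holds for the *reduced graph* on any set $V$ of hubs, obtained by fixing the pairings at all other hubs.

Pair the ends at the hubs of $V$ one at a time, uniformly. At most one choice closes a loop at each step, so

$$1\le\text{average of }2^{\#\text{loops through }V}\le\Big(\frac{(2j)!!}{(2j-1)!!}\Big)^{|V|}\le(2\sqrt j)^{|V|}. \tag{7}$$

The first inequality gives the known bound [16]

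$$\#\text{Eulerian orientations of the reduced graph}\ \ge\ 2^{j|V|}(2\sqrt j)^{-|V|}. \tag{8}$$

We now show that $\Gamma$ is well connected. The cells form a coarse torus. For a coarse bond $e$, let $I_e$ consist of the $2N^3$ cubes of its two cells. Let $V_e$ consist of the cubes within horizontal distance $16R$ of its center. We identify cubes with their hubs.

A random set of coarse bonds is *$\varepsilon$-sparse* if it contains any given $k$ bonds with probability at most $\varepsilon^k$. It is *rare* if this holds with $\varepsilon=o(1)$. A union of $l$ sets that are $\varepsilon$-sparse is $l\varepsilon^{1/l}$-sparse.

An *exit* of $e$ is an end of a hub in $I_e$ whose loop reaches a hub outside $V_e$ before returning to a hub of $I_e$. Put $\Lambda=\log\log R$.

**Lemma 6.** *Coarse bonds with more than $\Lambda^5R$ exits are rare.*

**Proof.** Let $k_*$ be the power of two in $(\frac1{20}\log_2R,\frac1{10}\log_2R]$. Follow each exit until it meets a hub outside $V_e$ or reaches distance $2^{k_*}R$. In the first case, give the arc the class $k\in\{4,8,\dots,k_*/2\}$ for which it ends at distance between $2^kR$ and $2^{2k}R$. In the second case, give it class $k_*$ and end it at the midpoint of the segment it has reached.

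Fix a direction on each loop. A bond with too many exits has $n_1=\lceil\Lambda^3R\rceil$ arcs of one class and one direction. Among any set of such bonds, a fraction at least $R^{-1/4}$ share the class and direction and are separated by $3\cdot2^{k_*}R$. It suffices to bound the probability for such a family by $e^{-R}$ per bond.

A hub endpoint is specified by a cube and one of $2j$ ends. An endpoint of class $k_*$ is specified by a site and the ordinal number of a segment. We may assume that this number is at most $R^2$. Indeed, by Lemma 1, sites with more segments cost $e^{-cR^2}$ each, so the bonds near them are rare. There are then at most $\exp[Cn_1(k+\Lambda)]$ specifications of the endpoints per bond.

Fix a specification, and place a source at the start and a sink at the end of each arc. Sources and sinks alternate along every loop, so a compatible orientation exists. The probability is therefore at most $2^{n_1}$ per bond times the weight with these sources and sinks.

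Now use (2). Take $\psi=\Lambda^2k$ within $3R$ of each bond and $\psi=0$ beyond $2^{k-1}R$, with logarithmic interpolation. This gains $\exp(-2n_1\Lambda^2k)$ per bond. Apply the chessboard estimate to the columns of side $R$. In a column containing sources or sinks, $\psi$ is constant. Its reflected weight is at most $Z$, since a loop with prescribed sources and sinks has at most one orientation. By Lemma 1, the other columns cost $\exp(C\beta\sum|\nabla\psi|^2)\le\exp(CR\Lambda^4k)$ per bond. The gain dominates all the costs. ∎

Fix $0<\alpha<1/4$. Call $e$ *expanding* if every cube of $V_e$ has a hub, and every $S\subset V_e$ with $\alpha\le|S\cap I_e|/|I_e|\le1-\alpha$ is joined to $V_e\setminus S$ by at least $c_\alpha j^{3/4}|I_e|$ edges of $\Gamma$.

**Lemma 7.** *For a suitable $c_\alpha>0$, non-expanding bonds are rare.*

**Proof.** By Lemmas 5 and 6, we need only consider bonds with all hubs present, few exits, and a set $S$ that violates the bound.

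Some displacement gives at least $c\alpha|I_e|$ pairs of cubes in $I_e$ that are separated by $S$. Split it into $O(j^{1/4})$ steps along the axes. For one such step $v$, up to sign, with $|v|\le Rj^{-1/4}$, there are sets

$$S^+\subset S\cap I_e,\qquad S^-=S^++v\subset I_e\setminus S,\qquad |S^\pm|=n=\lceil c\alpha j^{-1/4}|I_e|\rceil .$$

Restrict to bonds with the same $v$ and disjoint $V_e$, which retains a fraction $c/N$ of them. Fix their sets $S^\pm$, at a cost $(Cj^{1/4}/\alpha)^n$ per bond, and take the unions.

Sever the loops only at the hubs of $S^\pm$. Every strand from $S^+$ to $S^-$ uses an exit or an edge between $S$ and $V_e\setminus S$. Note that $jn\ge c\alpha j^{1/8}R$, which is much larger than $\Lambda^5R$. For any fixed $\chi>0$, a small $c_\alpha$ therefore ensures at most $\chi jn$ such strands per bond. We bound the probability of this event.

A marked box is selected with probability at most $1/n_0$. Sum over the boxes, and over the pairings using (7). By (5) and (6), each hub then contributes

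$$r^C\Big(\frac2{1+m}\Big)^j$$

times $r^{-2j}$ times the sum over its list of sites. Each severed strand now has weight one.

Color a severed strand $-$ if both its ends lie in $S^-$, and $+$ otherwise. Every chosen site of $S^+$ has color $+$ on both sides. All but $\chi jn$ chosen sites of $S^-$ per bond have color $-$ on both sides. Give each exception a weight $\vartheta<1$, at a cost $\vartheta^{-\chi jn}$ per bond.

Let $\bar\sigma$ be the spatial average of $\sigma$ in a box at the start of $J_2$. Each site sum in $S^+$ gives at most $(1+\bar\sigma)/2\le e^{\bar\sigma}/2$. In $S^-$, a site without a color change gives at most

$$(1-\bar\sigma)/2+\vartheta\le e^{-\bar\sigma+2\vartheta}/2 .$$

The right side is at least $1/6$. Sites with a color change are therefore accounted for by cuts spread over $J_2$, with total intensity $6\vartheta j$ per box. By admissibility, $\bar\sigma$ differs from the average over the whole box by at most $C\delta$.

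Let $u^\pm$ have integral $j$ on each chosen box of $S^\pm$. The probability is thus at most

$$\big[r^C(1+m)^{-2j}\vartheta^{-\chi j}e^{C(\vartheta+\delta)j}\big]^{|S^+|}\ \max E_\kappa e^{\sigma(u^+-u^-)},$$

where the maximum is over the boxes. Average $u^\pm$ over the cubes by (4), translate by $v$ using Lemma 2, and combine the three steps by Hölder's inequality. The logarithm of the last factor is at most

$$j|S^+|\Big[C_s\sqrt{j/r}+C|v|\sqrt{j/D^3}+C\vartheta\Big]=j|S^+|\,[C\vartheta+o(1)],$$

because $|v|\sqrt{j/D^3}\le Cj^{-1/16}$. Since $\delta$ is small, we can choose $\vartheta$ and then $\chi$ so that the total is at most $e^{-mjn}\le e^{-R}$ per bond. As $R/N\to\infty$, the lemma follows. ∎

Next we extract a flow on the coarse torus. Sort the coarse bonds into $C_0\ge2$ classes so that the sets $V_e$ within a class are disjoint. Assign each edge of $\Gamma$ independently to a uniformly random class. For expanding $e$, let $\mathcal A_e$ be the edges of its class that join distinct hubs of $V_e$. For other $e$, let $\mathcal A_e$ be empty. In each cell $v$, choose a cube $x_v$ uniformly. The *terminals* of $e=(v,v')$ are $x_v$ and $x_{v'}$.

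Freeze the arrows on all unused edges, and freeze the out-degrees of each $\mathcal A_e$ except at its terminals. Let $n_e$ be its out-degree at the first terminal, and let $K_e(n_e)$ count its orientations with these out-degrees. Then $n$ is an integer flow with fixed divergence and weight $\prod_eK_e(n_e)$. Given an integer $M$ and $\varepsilon>0$, call $e$ *smooth* if

$$|\log K_e(n_e+i)-\log K_e(n_e)|\le\varepsilon\qquad\text{for }|i|\le2M+2 .$$

**Lemma 8.** *For any $M$ and $\varepsilon$, the non-smooth bonds are $\varepsilon$-sparse if $\alpha$ is small and $\beta$ is large.*

**Proof.** Fix $\Gamma$ and an expanding bond, and drop the index $e$. Consider any law of the arrows $o$ on the edges inside $V$. Suppose that its entropy $\mathsf H$ falls short of the maximum by at most $C|I|\log j$. We first show that the bond is then non-smooth with probability at most $C\alpha+o(1)$.

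By the Chernoff bound, with probability $1-o(1)$ every set $S$ in the definition of expansion has $|\partial S|\ge h|I|$ in $\mathcal A$, where $h=c_\alpha j^{3/4}/2C_0$. Let $S_0$ minimize $|\partial S|-h|S\cap I|$ subject to $|S\cap I|\le(1-\alpha)|I|$. Then $|S_0\cap I|<\alpha|I|$. Comparing $S_0$ with $S\cup S_0$ gives $|\partial S|\ge h|(S\cap I)\setminus S_0|$ whenever $|S\cap I|\le|I|/2$. Integration over level sets now yields

$$\sum_{x\in I\setminus S_0}|f(x)-{\rm median}_If|\le\frac1h\sum_{xy\in\mathcal A}|f(x)-f(y)| . \tag{9}$$

Let $q$ be the out-degree vector in $\mathcal A$, and let $W(q)$ count the orientations with this vector. For an edge $i\in\mathcal A$, put

$$\epsilon_i=3\log2-\mathsf H(o_i|o_{\mathcal A\setminus i})-\mathsf H(o_i|q)-\mathsf H'(o_i|q).$$

In $\mathsf H'$, the orientation is resampled uniformly given $q$. We claim that

$$E\sum_{i\in\mathcal A}\epsilon_i\le C|I|\log j. \tag{10}$$

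The entropy deficit of an edge set has increments $\log2-\mathsf H(o_i|o_{\mathcal A\setminus i})$, which increase with the set. Its mean is therefore convex in the sampling density. Its derivative at density $1/C_0$ is at most twice the full deficit. This form of Han's inequality bounds the first contribution to (10). By subadditivity, each of the other two is at most the deficit plus $\mathsf H(q)\le|V|\log(2j+1)$.

Let $\zeta$ be an independent uniform variable on $[0,\varepsilon]$, and let $\Psi_x$ be the law of $(q-1_x,\ \log W(q)+\zeta)$. For $i=xy$ we have

$$\|\Psi_x-\Psi_y\|_1\le C\sqrt{\epsilon_i}/\varepsilon .$$

To prove this, make three changes to $\Psi_x$. First, restrict to the event that $i$ points out of $x$, and multiply the measure by two. Then $q-1_x$ is the out-degree vector $q'$ of $\mathcal A\setminus i$. Second, replace $W(q)$ by twice the number of orientations of $\mathcal A\setminus i$ with vector $q'$. The ratio of these numbers is twice the probability of the event under uniform resampling. Third, remove the restriction and its factor two. By Pinsker's inequality, the errors are controlled by the second, third and first entropy in $\epsilon_i$, respectively. The resulting law is symmetric in $x$ and $y$.

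Apply (9) to the densities of the $\Psi_x$, and use (10) and the Schwarz inequality. For terminals $x,x'$ outside $S_0$, the mean of $\|\Psi_x-\Psi_{x'}\|_1$ is at most $C\sqrt{j\log j}/(\varepsilon h)=o(1)$. Thus the law of $(q,\log W(q)+\zeta)$ is nearly invariant under adding $1_x-1_{x'}$ to its first entry. The same holds for any bounded multiple. On the support of this law, the second entry lies in $[\log W(q),\log W(q)+\varepsilon]$. This gives smoothness with the claimed probability.

Return to the uniform Eulerian orientation. Fix a small $\varepsilon'$ and take $C\alpha<\varepsilon'/2$. Given $\Gamma$ and its arrows, call an expanding bond *rough* if it is non-smooth with conditional probability above $\varepsilon'$. Suppose that, given $\Gamma$, some $k$ bonds of one class are all rough with probability at least $e^{-k|I|}$. Condition on this event. By (8) for the union of their sets $V_e$, the total entropy deficit is at most $Ck|I|\log j$. One of the bonds then satisfies the hypothesis above, which contradicts its roughness.

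Rough bonds are therefore rare. Within one class, the remaining expanding bonds fail independently with probability at most $\varepsilon'$. Lemma 7 and a small choice of $\varepsilon'$ complete the proof. ∎

The last step concerns general integer flows. It combines the two-sided shift and the rigid treatment of bad regions in Ref. [17] with the island decomposition of Ref. [18].

**Lemma 9.** *For every $\eta>0$ there are $M$ and $\varepsilon$ with the following property. On a sufficiently large torus, let $n$ be an integer flow whose law, given random weights $K$ and its divergence, is $Z_0^{-1}\prod_eK_e(n_e)$. Suppose the non-smooth bonds are $\varepsilon$-sparse. Let $Z_\pm$ be the partition functions with the divergence changed by $\pm(1_0-1_w)$, where $2\le|w|\le\frac13(\text{side})$. Then*

$$E\,\frac{Z_++Z_-}{Z_0}\ge|w|^{-\eta}.$$

**Proof.** We first make the flow real. Give each face an independent uniform variable $\theta\in[0,1)$ and put $y=n+{\rm curl}\,\theta$. Regarding $\theta$ modulo one, the reference measure is invariant under the *shift* $(y,\theta)\to(y+{\rm curl}\,\psi,\theta+\psi)$ for every real $\psi$.

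Draw independent $\xi_e$ with density $g(\xi)\propto\exp[-1/(1-\xi^2/M^2)]$ on $(-M,M)$, and record $c_e=y_e-\xi_e$. Declare $e$ open with probability

$$\min_{|i-c_e|\le M+1}K_e(i)/K_e(n_e).$$

The other bonds form a $2\varepsilon$-sparse set $\mathcal D_0$ of defects. Given the records, the density has a factor $g(y_e-c_e)$ for each open bond and a local factor for each defect. With $d_e=1-|\xi_e|/M$,

$$|(\log g)''(\xi_e)|\le CM^{-2}d_e^{-3},\qquad P(d_e<z)\le Ce^{-1/(2z)} . \tag{11}$$

We remove the defects in stages. Fix a large absolute constant $\ell_0$ and set $\ell_{k+1}=\ell_k^{3/2}$. At stage $k$, an *island* is a set $\mathcal D_k\cap B(x,10\ell_k)$, with $x\in\mathcal D_k$, such that $B(x,2\ell_{k+1})$ contains no further point of $\mathcal D_k$. We try to remove each island in turn, and the remaining points form $\mathcal D_{k+1}$. A removed island leaves a *scar* $B(x,6\ell_k^{5/4})$.

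The procedure changes $y$ only inside scars. Given all records, it also preserves a factorization of the density into three kinds of terms:

- factors $g$;
- factors supported within $\ell_k$ of a point of $\mathcal D_k$;
- factors supported in a scar and invariant under shifts that are constant there.

Let $\Phi_k$ collapse the ball of radius $7\ell_k^{5/4}$ about each stage-$k$ scar to its center. Let it be the identity beyond radius $\ell_{k+1}/3$, with linear radial interpolation. Its Lipschitz constant is $1+O(\ell_k^{-1/4})$. Thus $\Phi=\Phi_{k-1}\circ\dots\circ\Phi_0$ is 2-Lipschitz, moves points by at most $\ell_k$, and is constant on every earlier scar.

For an island at $x$, make successive attempts at the radii $\varrho=8^i\ell_k$ between $64\ell_k$ and $\ell_k^{5/4}$. Let $\psi$ be the piecewise linear function of $|\Phi(\cdot)-x|$ that equals $1$ up to $2\varrho$ and $0$ beyond $3\varrho$. Let $F(z)$ be the product of the factors $g$ with ${\rm curl}\,\psi\ne0$, evaluated after the shift $z\psi$. Draw $z$ uniformly from $[0,1]$, and perform that shift with probability

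$$\min_{0\le z'\le1}F(z-z')/F(0).$$

We record the outcome but not $z$. After acceptance, the density at the new point has $F(0)$ replaced by $\min_{z'}F(-z')$. The product of the island's factors is replaced by its average over all constant shifts. Both new factors are invariant under constant shifts, so the island is removed. After rejection, we also record whether the attempt was *tame*, meaning that

$$|(\log F)''(z)|\le C_1/M^2\quad\text{for }|z|\le M .$$

The resulting factor is attached to the island. It lies where the next attempt has $\psi=1$.

The integer shifts $\pm M\psi$ change only $F$. Hence $E[F(\pm M)/F(0)]\le1$ given all previous records, and both ratios are at most $M$ except with probability $2/M$. For a tame attempt this implies $|(\log F)'(0)|\le(\log M+C_1)/M$. A tame rejection thus has conditional probability at most $C\log M/M$.

Since $|{\rm curl}\,\psi|\le2/\varrho$, the attempt is tame if all $d_e\ge\varrho^{-1/10}$ and $\sum d_e^{-3}\le C\varrho^2$ in $B(x,5\varrho)$. These conditions involve only the original independent $\xi_e$. By (11) and Hoeffding's inequality, they hold for all possible stage-$k$ attempts near a given point, except with probability $\exp(-\ell_k^{1/20})$.

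If $x\in\mathcal D_{k+1}$, then either its island failed every attempt, or $\mathcal D_k$ contains $x$ and a point at distance between $10\ell_k$ and $2\ell_{k+1}$ from it. Iterating this alternative gives a binary tree. A tree of level $k$ lies within $3\ell_k$ of its root, so its two subtrees are disjoint. Its leaves are initial defects, violations of the conditions on $\xi$, or complete runs of tame rejections.

For each of these three kinds of leaf, the probability bounds multiply. Hölder's inequality combines the kinds at the cost of cube roots. A run has at least $c\log\ell_k$ attempts. For large $M$, the total weight $p_k$ of the trees with a given root therefore obeys

$$p_0=(2\varepsilon)^{1/3},\qquad p_{k+1}\le C\ell_{k+1}^2p_k^2+\tfrac12\ell_k^{-12}.$$

For small $\varepsilon$, induction gives $P(x\in\mathcal D_k)\le p_k\le\ell_k^{-8}$.

Stop when $\ell_{k+1}$ exceeds a tenth of the side. Call the history *good* if no defect remains and no $\mathcal D_k$ came within $\ell_{k+1}$ of $0$ or $w$. Its probability is at least $1-C\sum\ell_k^{-5}\ge3/4$.

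Let $\Theta$ be an $\mathbb R/\mathbb Z$-valued function with opposite unit vortices at $0$ and $w$. Choose it constant beyond distance $C|w|$, with $|\nabla\Theta|\le C/{\rm dist}(\cdot,\{0,w\})$. For a good history, the final map $\Phi$ is the identity near the vortices and reduces distances to them by at most a factor two. The lifted increments of $\Theta\circ\Phi$ therefore define a real flow $h$ with divergence $1_0-1_w$. It vanishes in the scars and satisfies $|h_e|\le C/{\rm dist}(e,\{0,w\})$.

The procedure is defined by the same rules for every divergence, and it preserves total weight. Shifting by $\pm(h,\Theta\circ\Phi)$ within each good history gives

$$E\frac{Z_\pm}{Z_0}\ge E\Big[1_{\rm good}\prod_e\frac{g(\xi_e\pm h_e)}{g(\xi_e)}\Big].$$

By (11) and Markov's inequality, outside an event of probability $1/4$ we have $|h_e|\le Md_e/2$ for all $e$ and $\sum h_e^2d_e^{-3}\le C\log|w|$. The geometric mean of the two products is then at least $|w|^{-C/M^2}$. Choose $M$ with $C/M^2\le\eta$. ∎

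**Proof of (ii).** Fix $t$ as in Lemma 5. Given $\eta$, choose $M$ and $\varepsilon$ by Lemma 9, and then $\alpha$ and $\beta_0$ by Lemma 8.

Let $W_0$ count the Eulerian orientations of $\Gamma$. Let $W_\pm$ count those whose out-degrees are instead $j\pm1$ at $x_0$ and $j\mp1$ at $x_w$. Summing over the frozen data, Lemma 9 gives $E[(W_++W_-)/W_0]\ge|w|^{-\eta}$.

Each ratio $W_\pm/W_0$ is the conditional mean of the same ratio for the reduced graph on $\{x_0,x_w\}$. That ratio vanishes unless a strand joins the two hubs, and it is at most $4j$ by (8). Hence

$$P(x_0\text{ and }x_w\text{ are joined by a spin strand})\ge|w|^{-\eta}/8j .$$

Such a strand passes through each of the two cells at the start of some $J_1$ or the end of some $J_3$. The number of these space-time points depends only on $\beta$. Thus

$$G(x,\tau)\ge c_\beta|w|^{-\eta} \tag{12}$$

for some $x$ with $|x-Rw|_\infty<R$ and some $\tau$ in a fixed finite set.

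Reflection positivity makes $G((n,0),0)$ log-convex over odd $n$. It is symmetric about $L/2$, so it is nonincreasing up to $L/2$. The same Schwarz inequality gives $G(x,\tau)\le G((n,0),0)$ for odd $n<x_1<L/2$. Taking $w=(\lceil n/R\rceil+2,0)$ in (12) proves the first bound.

For the second, sum (12) over $|w|\le n/4R$. The spectral representation shows that $\sum_{x,y\in[1,n]^2}G(x-y,\tau)$ is largest at $\tau=0$. Bounded values of $n/R$ are covered by the diagonal terms. ∎

In conclusion, we have proved that strongly repulsive two-species hardcore bosons have algebraic pair order at all sufficiently low temperatures, while each species separately has only short-range coherence. This establishes in the thermodynamic limit the phase indicated by the simulations of Refs. [4,5]. The proof relies on (N), and its threshold for $U/t$ is not explicit. It therefore does not certify the particular coupling simulated in Ref. [5], nor does it determine the critical behavior at the transition.

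---

[1] A. B. Kuklov and B. V. Svistunov, Phys. Rev. Lett. **90**, 100401 (2003).

[2] Y.-G. Zheng *et al.*, arXiv:2403.03479.

[3] Ş. G. Söyler, B. Capogrosso-Sansone, N. V. Prokof'ev, and B. V. Svistunov, New J. Phys. **11**, 073036 (2009).

[4] B. Capogrosso-Sansone, Ş. G. Söyler, N. V. Prokof'ev, and B. V. Svistunov, arXiv:0912.1865.

[5] T. Ohgoe and N. Kawashima, arXiv:1009.3555.

[6] J. Fröhlich and T. Spencer, Commun. Math. Phys. **81**, 527 (1981).

[7] P. Dario, D. van Engelenburg, and C. Garban, arXiv:2604.24743.

[8] J. Fröhlich, B. Simon, and T. Spencer, Commun. Math. Phys. **50**, 79 (1976); F. J. Dyson, E. H. Lieb, and B. Simon, J. Stat. Phys. **18**, 335 (1978).

[9] N. Chadha, T. Wang, P. A. Nosov, M. G. Scheer, and E. Khalaf, arXiv:2611.03241.

[10] A. Mishra and A. Senthilkumar, arXiv:2612.23527.

[11] B. Tóth, Lett. Math. Phys. **28**, 75 (1993); M. Aizenman and B. Nachtergaele, Commun. Math. Phys. **164**, 17 (1994); D. Ueltschi, J. Math. Phys. **54**, 083301 (2013).

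[12] J. Fröhlich, R. Israel, E. H. Lieb, and B. Simon, Commun. Math. Phys. **62**, 1 (1978).

[13] M. Aizenman, E. H. Lieb, R. Seiringer, J. P. Solovej, and J. Yngvason, Phys. Rev. A **70**, 023612 (2004).

[14] R. Bhatia, *Matrix Analysis* (Springer, 1997), Theorem IX.3.1.

[15] O. A. McBryan and T. Spencer, Commun. Math. Phys. **53**, 299 (1977); T. Koma and H. Tasaki, Phys. Rev. Lett. **68**, 3248 (1992).

[16] A. Schrijver, Combinatorica **3**, 375 (1983).

[17] C.-E. Pfister, Commun. Math. Phys. **79**, 181 (1981); D. Ioffe, S. Shlosman, and Y. Velenik, Commun. Math. Phys. **226**, 433 (2002).

[18] P. Gács, J. Comput. Syst. Sci. **32**, 15 (1986); B. Durand, A. Romashchenko, and A. Shen, J. Comput. Syst. Sci. **78**, 731 (2012).
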